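\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[breaklinks]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Metric $K$-convexity and a dichotomy for $\ell_1$]{Metric $K$-convexity and a sharp dichotomy for finite subsets of $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every infinite dimensional Banach space $X$, either all finite subsets of $\ell_1$ embed into $X$ almost isometrically, or the worst distortion in $X$ of an $n$-point subset of $\ell_1$ is $(\log n)^{1/2-o(1)}$. Thus the Bourgain--Milman--Wolfson dichotomy holds with a universal exponent, namely that of Hilbert space. The proof rests on a metric inequality whose best constant is equivalent to the $K$-convexity constant. The same exponent is obtained for targets of dimension $\exp((\log n)^{o(1)})$. It also follows that the extension theorem of Johnson, Lindenstrauss and Benyamini is sharp for mappings from $\ell_1$ to $\ell_1$, which settles a question recorded by Mendel and Naor.
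\end{abstract}

\maketitle

\section{Introduction}

The main result of this paper determines, up to lower order factors, how well the finite subsets of $\ell_1$ embed into an {\em arbitrary} infinite dimensional Banach space. There are only two possibilities. Either the target contains all of them almost isometrically, or it performs essentially no better than Hilbert space.

The obstruction is a finite set that consists of the integer parts of certain polynomials on the discrete cube. We show that a Lipschitz mapping on this set can be differentiated in all the coordinate directions of the ambient $L_1$ space at once, even though the set has far fewer points than a net of that space. This brings Pisier's $K$-convexity theorem into play. It also gives a purely metric description of the $K$-convexity constant.

The starting point was a question in the work~\cite{MN13} of Mendel and Naor. It asks whether Lipschitz extension from separated subsets of $\ell_1$ can beat the trivial bound, and it was motivated there by dimension reduction. We answer both the extension question and the underlying dimension reduction question.

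The subsections below give the background and the precise statements. All Banach spaces are real and nonzero, and logarithms are natural. We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. A subscript indicates a permitted dependence of $C$. Finite sets carry the uniform probability measure.

\subsection{The dichotomy}

For a finite metric space $(M,d_M)$ and a Banach space $X$, let $c_X(M)$ be the infimum over those $D\ge 1$ for which there is $F:M\to X$ with
$$
\forall\, x,y\in M,\qquad \frac{d_M(x,y)}{D}\le \|F(x)-F(y)\|_X\le d_M(x,y).
$$
Define
$$
D_n(X)\eqdef \sup\left\{c_X(M):\ M\subseteq \ell_1,\ |M|\le n\right\}.
$$
Enflo~\cite{Enf69} proved that $D_n(\ell_2)\gtrsim\sqrt{\log n}$. Chang, Naor and Ren~\cite{CNR}, sharpening~\cite{ALN08}, proved the matching bound $D_n(\ell_2)\lesssim \sqrt{\log n}$. By Dvoretzky's theorem,
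\begin{equation}\label{eq:upper}
\dim X=\infty\implies D_n(X)\lesssim \sqrt{\log n}.
\end{equation}

A Banach space has {\em nontrivial type} if it has Rademacher type $p$ for some $p>1$. If $X$ does not have nontrivial type then it contains every $\ell_1^m$ almost isometrically (see~\cite{Mau03}), so $D_n(X)=1$ for all $n$. Bourgain, Milman and Wolfson~\cite{BMW86} showed that otherwise $D_n(X)$ grows at least like a power of $\log n$.

The known lower bounds on this power depend on $X$. The discrete cube gives $(\log n)^{1-1/p}$ if $X$ has type $p$; see~\cite{BMW86,Pis86}, and~\cite{IVV20} for this exact form. Diamond and Laakso graphs give $(\log n)^{1/q}$ if the modulus of convexity of $X$ has power type $q$; see~\cite{LN04,JS09,MN13b}. Both exponents can be arbitrarily small simultaneously, as happens for $\ell_p(\ell_q)$ with $p$ close to $1$ and $q$ large. We prove that the true exponent does not depend on $X$.

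\begin{theorem}\label{thm:main}
There are sets $M_n\subseteq \ell_1$ with $|M_n|=n$ such that for every Banach space $X$ of nontrivial type there is $C_X\in (0,\infty)$ for which
$$
\forall\, n\ge 3,\qquad c_X(M_n)\ge \sqrt{\log n}\cdot e^{-C_X\sqrt{\log\log n}}.
$$
Consequently, every infinite dimensional Banach space $X$ satisfies exactly one of the following statements.
\begin{itemize}
\item $D_n(X)=1$ for every $n$.
\item $D_n(X)=(\log n)^{\frac12-o(1)}$ as $n\to\infty$.
\end{itemize}
\end{theorem}

For general $n$-point metric spaces and targets of nontrivial type, the worst distortion is of order $\log n$ by Lafforgue's expanders~\cite{Laf09}. Expanders do not embed into $\ell_1$ with bounded distortion, so they do not bear on Theorem~\ref{thm:main}.

The lower order factor can be reduced for lattices.

\begin{theorem}\label{thm:lattice}
If $X$ is a Banach lattice of nontrivial type then for every $n\ge 16$ we have
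$$
D_n(X)\gtrsim_X \sqrt{\frac{\log n}{\log\log n}}.
$$
\end{theorem}

Our method does not remove the lower order factors altogether.

\begin{question}
Is $D_n(X)\gtrsim_X\sqrt{\log n}$ whenever $X$ has nontrivial type?
\end{question}

\subsection{Metric $K$-convexity}\label{sec:intro K}

For $\omega\in \{-1,1\}^s$ and $A\subseteq \{1,\ldots,s\}$ write $\omega_A=\prod_{i\in A}\omega_i$. The Walsh projection of degree $d$ of a function $u:\{-1,1\}^s\to X$ is
$$
W_du(\xi)\eqdef \sum_{|A|=d}\xi_A\,\E_\omega\left[\omega_Au(\omega)\right].
$$
Let $K_d(X)\in [1,\infty]$ be the supremum over $s$ of the norm of $W_d$ on $L_2(\{-1,1\}^s;X)$. The quantity $K(X)=K_1(X)$ is the $K$-convexity constant of $X$. Pisier proved that $K(X)<\infty$ if and only if $X$ has nontrivial type~\cite{Pis82}, and that $K(X)\lesssim \log(1+\dim X)$~\cite{Pis80}.

So the finiteness of $K(X)$ has a metric characterization by~\cite{BMW86}. The value of $K(X)$ is a finer invariant, and we are not aware of an earlier metric description of it.

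For each $s\in \N$ fix an injection $\tau:\{-1,1\}^s\to (0,1/2)$. For $z\in \R^s$ define $\Phi(z)\in L_1(\{-1,1\}^s)$ by
$$
\Phi(z)(\omega)\eqdef \big\lfloor \langle z,\omega\rangle+\tau(\omega)\big\rfloor.
$$
Consider the finite metric space $\Gamma_s\eqdef \Phi\big((-4s^2,4s^2)^s\big)$. Let $Z$ and $\xi$ be independent and uniformly distributed on $[-s^2,s^2]^s$ and $\{-1,1\}^s$, respectively.

\begin{definition}[metric $K$-convexity]
For a metric space $(X,d_X)$, let $K^{\mathrm{met}}(X)$ be the infimum over those $K\in (0,\infty]$ such that for every $s\in \N$, every $F:\Gamma_s\to X$ satisfies
\begin{equation}\label{eq:def metric K}
\E\Big[d_X\big(F(\Phi(Z+s\xi)),F(\Phi(Z))\big)\Big]\le Ks\|F\|_{\Lip}.
\end{equation}
\end{definition}

If $X$ embeds into $Y$ with distortion $D$ then $K^{\mathrm{met}}(X)\le DK^{\mathrm{met}}(Y)$. The distance between $\Phi(Z+s\xi)$ and $\Phi(Z)$ is of order $s^{3/2}$. Hence~\eqref{eq:def metric K} says that Lipschitz mappings contract these pairs, on average, by a factor of order $\sqrt{s}/K$.

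\begin{theorem}\label{thm:K}
Every Banach space $X$ satisfies
$$
\tfrac12K(X)\le K^{\mathrm{met}}(X)\le 7K(X).
$$
\end{theorem}

\subsection{Low dimensional targets}

Brinkman and Charikar~\cite{BC05} showed that some $n$-point subsets of $\ell_1$ require $k\ge n^{\Omega(1/D^2)}$ in order to embed into $\ell_1^k$ with distortion $D$. Their result concerns the target norm $\ell_1^k$. It left open whether bounded distortion is attainable in {\em some} normed space of dimension $(\log n)^{O(1)}$; see~\cite{MN13} and~\cite[Sec.~4]{Nao17}. For the subject in general see~\cite{Nao18}, and for recent progress on $\ell_p$ with $p>1$ see~\cite{NR26,OAI26b}.

The sets of Theorem~\ref{thm:main} give a negative answer, with the optimal exponent.

\begin{theorem}\label{thm:dim}
For every $n\ge 3$ and every $k$-dimensional normed space $X$, writing $L=10^4\log(k+1)$, we have
$$
c_X(M_n)\ge \max\left\{\sqrt{\log n}\cdot e^{-\sqrt{2\log L\cdot \log\log n}},\ \frac{\sqrt[4]{\log n}}{L}\right\}.
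$$
\end{theorem}

If $k\le \exp((\log n)^{o(1)})$ then the first bound is $(\log n)^{1/2-o(1)}$. By~\cite{CNR} and the Johnson--Lindenstrauss lemma~\cite{JL84}, distortion $O(\sqrt{\log n})$ is attained in a Euclidean space of dimension $O(\log n)$. So in this range of dimensions the freedom to choose the norm yields only a lower order gain. The second bound shows that distortion $D$ requires
$$
k+1\ge \exp\left(\frac{\sqrt[4]{\log n}}{10^4D}\right).
$$
We do not know whether the exponent $1/4$ is optimal here.

\subsection{Lipschitz extension}

For $\e\in (0,1)$ call a subset $S$ of a metric space {\em $\e$-separated} if its nonzero distances are all at least $\e\diam(S)$. As in~\cite{MN13}, let $e_\e(X,Y)$ be the infimum over those $E\ge 1$ such that every Lipschitz $f:S\to Y$ on an $\e$-separated set $S\subseteq X$ has an $E\|f\|_{\Lip}$-Lipschitz extension to $X$. Johnson, Lindenstrauss and Benyamini~\cite{JL84} proved that $e_\e(X,Y)\lesssim 1/\e$ whenever $Y$ is a Banach space. Building on Kalton's work, Mendel and Naor~\cite{MN13} showed that this is sharp when $X=\ell_2$ and $Y$ is a suitable subspace of $\ell_1$.

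The target $\ell_1$ itself behaves differently. Naor~\cite{Nao26} recently proved that Lipschitz mappings from subsets of $\ell_2$ into $L_1$ extend with bounded loss, and it is proved in~\cite{OAI26a} that $\ell_1$ has metric Markov cotype $2$. These results do not address the question, recorded in~\cite{MN13}, whether $e_\e(\ell_1,\ell_1)=o(1/\e)$.

\begin{theorem}\label{thm:ext}
For every $\e\in (0,1)$ we have $e_\e(\ell_1,\ell_1)\asymp 1/\e$.
\end{theorem}

It is reported in~\cite{MN13}, with a reference to then forthcoming work, that $e_\e(\ell_1,\ell_1)=o(1/\e)$ would imply dimension reduction in $\ell_1$. The link between the two problems is therefore not ours. Section~\ref{sec:ext} contains a direct argument that applies to every $\e$.

\section{An inequality for rounded subspaces of $L_1$}\label{sec:ineq}

Let $\Omega$ be a finite set. Let $w_1,\ldots,w_Q:\Omega\to \{-1,1\}$ be orthonormal in $L_2(\Omega)$, and write $w=(w_1,\ldots,w_Q)$. For a Banach space $X$ and $u:\Omega\to X$ define
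$$
\Pi u(\xi)\eqdef \E_\omega\big[\langle w(\xi),w(\omega)\rangle u(\omega)\big]=\sum_{i=1}^Qw_i(\xi)\E[w_iu].
$$
Let $\|\Pi\|_X$ be the norm of $\Pi$ from $L_\infty(\Omega;X)$ to $L_1(\Omega;X)$. Since $\Pi$ fixes $w_1x$ for every $x\in X$, we have $\|\Pi\|_X\ge 1$.

Fix an injection $\tau:\Omega\to (0,1/2)$. Define $\Phi:\R^Q\to L_1(\Omega)$ and $M(w)\subseteq L_1(\Omega)$ by
$$
\Phi(z)(\omega)\eqdef \big\lfloor \langle z,w(\omega)\rangle+\tau(\omega)\big\rfloor,\qquad M(w)\eqdef \Phi(U),
$$
where $U=(-4Q^2,4Q^2)^Q$. When $\Omega=\{-1,1\}^s$ and $w(\omega)=\omega$, this is the space $\Gamma_s$ of Section~\ref{sec:intro K}.

Let $Z$ and $\xi$ be independent and uniformly distributed on $[-Q^2,Q^2]^Q$ and $\Omega$, respectively. Consider the random points
\begin{equation}\label{eq:pair}
\mathsf{x}\eqdef \Phi(Z)\qquad\mathrm{and}\qquad \mathsf{y}\eqdef \Phi(Z+Qw(\xi))
\end{equation}
of $M(w)$. Because $\langle w(\xi),w(\omega)\rangle$ is an integer,
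\begin{equation}\label{eq:difference}
\forall\, \omega\in \Omega,\qquad \mathsf{y}(\omega)-\mathsf{x}(\omega)=Q\langle w(\xi),w(\omega)\rangle.
\end{equation}

The function $\Phi$ jumps across the hyperplanes
$$
H_{\omega,j}\eqdef \left\{z\in \R^Q:\ \langle z,w(\omega)\rangle+\tau(\omega)=j\right\},\qquad (\omega,j)\in \Omega\times \Z.
$$
These hyperplanes are distinct. Indeed, $H_{\omega,j}=H_{\omega',j'}$ forces $w(\omega)=\pm w(\omega')$ and $j-\tau(\omega)=\pm(j'-\tau(\omega'))$ with the same sign. The minus sign is impossible because $\tau(\omega)+\tau(\omega')\in (0,1)$. The plus sign gives $\tau(\omega)=\tau(\omega')$, and hence $(\omega,j)=(\omega',j')$.

\begin{lemma}\label{lem:count}
$|M(w)|\le \left(19Q^3|\Omega|\right)^Q$.
\end{lemma}

\begin{proof}
If $H_{\omega,j}$ meets $U$ then $|j|\le 4Q^3$. So the number $h$ of hyperplanes that meet $U$ is at most $9Q^3|\Omega|$. For $z\in U$, the value $\Phi(z)$ is determined by the position of $z$ relative to each of them: on it, or on one of its two sides.

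Let $f(h,Q)$ be the largest possible number of such patterns for $h$ hyperplanes in $\R^Q$. Adding one hyperplane splits each face that it crosses into three, so $f(h,Q)\le f(h-1,Q)+2f(h-1,Q-1)$. By induction,
\begin{equation*}
f(h,Q)\le \sum_{i=0}^Q2^i\binom{h}{i}\le (2h+1)^Q.\qedhere
\end{equation*}
\end{proof}

All of our results follow from the next proposition.

\begin{proposition}\label{prop:main}
For every Banach space $X$ and every $F:M(w)\to X$,
\begin{equation}\label{eq:main ineq}
\E\big[\|F(\mathsf{y})-F(\mathsf{x})\|_X\big]\le 7Q\,\|\Pi\|_X\|F\|_{\Lip}.
\end{equation}
Consequently,
\begin{equation}\label{eq:distortion}
c_X(M(w))\ge \frac{\E_{\xi,\omega}\big[|\langle w(\xi),w(\omega)\rangle|\big]}{7\|\Pi\|_X}.
\end{equation}
\end{proposition}

\begin{proof}
Estimate~\eqref{eq:distortion} follows from~\eqref{eq:difference} and~\eqref{eq:main ineq}. To prove~\eqref{eq:main ineq}, assume that $\|F\|_{\Lip}\le 1$ and set $G=F\circ\Phi:U\to X$. This function takes finitely many values, and it is constant on each open cell of the arrangement $\{H_{\omega,j}\}$. Let $\sigma$ denote $(Q-1)$-dimensional Hausdorff measure.

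We first choose a smoothing kernel. Let $Y_1$ be uniform on $[-\frac12,\frac12]^Q$. Let $Y_2$ be independent of $Y_1$, with a smooth density supported in the same cube. The density $\kappa$ of $Y=Y_1+Y_2$ is smooth and supported in $[-1,1]^Q$. For $\omega\in \Omega$, the random variable $\langle Y,w(\omega)\rangle$ has the continuous density
$$
t\mapsto \frac{1}{\sqrt{Q}}\int_{\{\langle y,w(\omega)\rangle=t\}}\kappa\, d\sigma .
$$
It is uniformly distributed modulo $1$, since this is true of its independent summand given by the first coordinate of $Y_1$. The periodization of its density is therefore identically $1$, which means that
\begin{equation}\label{eq:periodization}
\forall (z,\omega)\in \R^Q\times\Omega,\qquad \frac{1}{\sqrt{Q}}\sum_{j\in \Z}\int_{H_{\omega,j}}\kappa(z-y)\,d\sigma(y)=1.
\end{equation}

Write $V=[-Q^2-Q,Q^2+Q]^Q$, so that $V+[-1,1]^Q\subseteq U$. For $z$ in a neighborhood of $V$ define
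$$
\overline{G}(z)\eqdef \E\big[G(z-Y)\big]=\int_U\kappa(z-y)G(y)\,dy.
$$
By the orthonormality of $w_1,\ldots,w_Q$, every $y\in [-1,1]^Q$ satisfies
$$
\|\Phi(z-y)-\Phi(z)\|_{L_1(\Omega)}\le 1+\|\langle y,w\rangle\|_{L_2(\Omega)}\le 1+\sqrt{Q}\le 2Q.
$$
Hence,
\begin{equation}\label{eq:smoothing error}
\forall\, z\in V,\qquad \|\overline{G}(z)-G(z)\|_X\le 2Q.
\end{equation}

Next we compute the derivative of $\overline{G}$. The hyperplanes are distinct, so $\sigma$-almost every $y\in H_{\omega,j}\cap U$ lies on no other one. When $H_{\omega,j}$ is crossed at such a point in the direction $w(\omega)$, the function $\Phi$ increases by $\mathbf{1}_{\{\omega\}}$. This increment has norm $1/|\Omega|$ in $L_1(\Omega)$. Therefore the jump
$$
J_\omega(y)\eqdef \lim_{t\to 0^+}\big(G(y+tw(\omega))-G(y-tw(\omega))\big)
$$
satisfies $\|J_\omega(y)\|_X\le 1/|\Omega|$. The unit normal of $H_{\omega,j}$ is $w(\omega)/\sqrt{Q}$. By the divergence theorem, applied in each cell, for $z\in V$ and $v\in \R^Q$ we have
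$$
\partial_v\overline{G}(z)=\sum_{\omega\in \Omega}\frac{\langle v,w(\omega)\rangle}{\sqrt{Q}}\sum_{j\in \Z}\int_{H_{\omega,j}\cap U}\kappa(z-y)J_\omega(y)\,d\sigma(y).
$$
Thus $\partial_v\overline{G}(z)=\E_\omega[\langle v,w(\omega)\rangle u_z(\omega)]$, where
$$
u_z(\omega)\eqdef \frac{|\Omega|}{\sqrt{Q}}\sum_{j\in \Z}\int_{H_{\omega,j}\cap U}\kappa(z-y)J_\omega(y)\,d\sigma(y).
$$
The function $u_z$ does not depend on $v$, and by~\eqref{eq:periodization} we have $\|u_z(\omega)\|_X\le 1$ for all $\omega$. The choice $v=w(\xi)$ gives $\partial_{w(\xi)}\overline{G}(z)=\Pi u_z(\xi)$, and so
\begin{equation}\label{eq:derivative}
\forall\, z\in V,\qquad \E_\xi\left[\big\|\partial_{w(\xi)}\overline{G}(z)\big\|_X\right]\le \|\Pi\|_X.
\end{equation}

Finally, fix $\xi\in \Omega$ and $t\in [0,Q]$. The point $Z+tw(\xi)$ is uniformly distributed on a cube of side $2Q^2$ that is contained in $V$. Its density is therefore at most $(1+1/Q)^Q\le e$ times the uniform density on $V$. It follows that
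\begin{align*}
\E\left[\big\|\overline{G}(Z+Qw(\xi))-\overline{G}(Z)\big\|_X\right]
&\le \int_0^Q\E\left[\big\|\partial_{w(\xi)}\overline{G}(Z+tw(\xi))\big\|_X\right]dt\\
&\le \frac{eQ}{\mathrm{vol}(V)}\int_V\E_\xi\left[\big\|\partial_{w(\xi)}\overline{G}(z)\big\|_X\right]dz\\
&\stackrel{\eqref{eq:derivative}}{\le} eQ\|\Pi\|_X.
\end{align*}
Together with~\eqref{eq:smoothing error}, this bounds the left hand side of~\eqref{eq:main ineq} by $eQ\|\Pi\|_X+4Q\le 7Q\|\Pi\|_X$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:dim}}\label{sec:main}

Proposition~\ref{prop:main} can give distortion of order $\sqrt{Q}$, while Lemma~\ref{lem:count} bounds $\log|M(w)|$ by about $Q\log|\Omega|$. To reach the exponent $1/2$ we need $\log|\Omega|=Q^{o(1)}$. We achieve this by taking for $w$ the Walsh functions of a large degree $d$.

\begin{proposition}\label{prop:all d}
For every $n\ge 3$ there is $M_n\subseteq \ell_1$ with $|M_n|=n$ such that for every Banach space $X$ and every $d\in \N$,
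\begin{equation}\label{eq:all d}
c_X(M_n)\ge \frac{(\log n)^{\frac{d}{2d+2}}}{150^dK_d(X)}.
\end{equation}
In particular, if $B\ge 1$ and $K_d(X)\le B^d$ for every $d\in \N$, then
\begin{equation}\label{eq:optimized}
c_X(M_n)\ge \sqrt{\log n}\cdot e^{-\sqrt{2\log(150B)\log\log n}}.
\end{equation}
\end{proposition}

\begin{proof}
Given integers $s\ge d\ge 1$, take $\Omega=\{-1,1\}^s$, $Q=\binom{s}{d}$ and $w(\omega)=(\omega_A)_{|A|=d}$. Denote the resulting set $M(w)$ by $M_{s,d}$. Since $Q\le 2^s$, Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:size}
\log|M_{s,d}|\le Q\log\left(19\cdot 2^{4s}\right)\le 6sQ.
\end{equation}

Here $\Pi=W_d$, so $\|\Pi\|_X\le K_d(X)$. For fixed $\xi$, the function $f(\omega)=\langle w(\xi),w(\omega)\rangle$ has degree $d$ and $\|f\|_2=\sqrt{Q}$. Bonami's inequality~\cite{Bon70} asserts that $\|f\|_4\le 3^{d/2}\|f\|_2$, and H\"older's inequality gives $\|f\|_2^3\le \|f\|_1\|f\|_4^2$. Hence,
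\begin{equation}\label{eq:first moment}
\|f\|_1\ge 3^{-d}\sqrt{Q}.
\end{equation}
By~\eqref{eq:distortion} we conclude that
\begin{equation}\label{eq:Msd}
c_X(M_{s,d})\ge \frac{\sqrt{Q}}{7\cdot 3^dK_d(X)}.
\end{equation}

For each integer $1\le d\le \frac{1}{12}\log n$, let $s=s(d)$ be the largest integer $s\ge d$ with $12s\binom{s}{d}\le \log n$. By~\eqref{eq:size} we have $|M_{s(d),d}|\le \sqrt{n}$. These sets thus have at most $\frac{1}{12}\sqrt{n}\log n\le n$ points in total. Let $M_n\subseteq \ell_1$ be an $n$-point set that contains an isometric copy of each of them.

If $d>\frac{1}{12}\log n$ then the right hand side of~\eqref{eq:all d} is at most $\sqrt{12d}/150^d<1$, so~\eqref{eq:all d} holds. Otherwise write $s=s(d)$ and $Q=\binom{s}{d}$. We have $\binom{s+1}{d}\le (d+1)Q\le 2dQ$. Also $s+1\le 2s\le 2dQ^{1/d}$, because $Q\ge (s/d)^d$. By the maximality of $s$,
$$
\log n<12(s+1)\binom{s+1}{d}\le 48d^2Q^{1+\frac1d}.
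$$
So $\sqrt{Q}\ge (\log n)^{d/(2d+2)}/(7d)$. Since $49d\cdot 3^d\le 150^d$, a substitution into~\eqref{eq:Msd} proves~\eqref{eq:all d}.

To deduce~\eqref{eq:optimized}, write $\mu=\log(150B)$ and $\nu=\log\log n>0$. For every integer $d\ge 0$,
$$
c_X(M_n)\ge \sqrt{\log n}\cdot \exp\left(-\frac{\nu}{2(d+1)}-d\mu\right).
$$
This is~\eqref{eq:all d} when $d\ge 1$, and it is trivial when $d=0$. For $d=\big\lceil\sqrt{\nu/(2\mu)}\big\rceil-1$, each of the two terms in the exponent is at most $\sqrt{\mu\nu/2}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $X$ has nontrivial type. Pisier's theorem~\cite{Pis82} provides $\phi\in (0,\pi/2)$ and $B_0\ge 1$ with the following property. For every $s\in \N$ and every $\zeta\in \mathbb{C}$ with $|\arg \zeta|\le \phi$, the operator
$$
S_\zeta\eqdef \sum_{j=0}^se^{-j\zeta}W_j
$$
has norm at most $B_0$ on the complexification of $L_2(\{-1,1\}^s;X)$. If $a=\pi/\tan\phi$ then the segment $a+i[-\pi,\pi]$ lies in this sector, and
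$$
W_d=\frac{1}{2\pi}\int_{-\pi}^\pi e^{d(a+it)}S_{a+it}\,dt.
$$
This gives the well known consequence $K_d(X)\le B_0e^{ad}\le (B_0e^a)^d$. The first assertion of the theorem now follows from~\eqref{eq:optimized}. The dichotomy follows by combining it with~\eqref{eq:upper} and with the fact that $D_n(X)=1$ if $X$ does not have nontrivial type.
\end{proof}

For $d=1$ the next lemma is Pisier's estimate~\cite{Pis80}. The proof is an adaptation of his argument.

\begin{lemma}\label{lem:finite dim}
If $\dim X=k$ then $K_d(X)\le (66\log(k+1))^d$ for every $d\in \N$.
\end{lemma}

\begin{proof}
All norms below refer to $L_2(\{-1,1\}^s;X)$. By John's theorem, $X$ is $\sqrt{k}$-isomorphic to a Hilbert space, so $\|W_j\|\le \sqrt{k}$ for all $j$. For $\rho\in [-1,1]$ the operator $\sum_j\rho^jW_j$ is an average of translations, so its norm is at most $1$.

Set $\ell=\max\{d,\lceil\log_2(k+1)\rceil\}$. Fix a unit vector $u$ and a unit functional $\psi$, and consider the polynomial
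$$
P(\rho)\eqdef \sum_{j=0}^\ell \left(\frac{\rho}{2}\right)^j\psi(W_ju).
$$
On $[-1,1]$ we have $|P|\le 1+\sqrt{k}\sum_{j>\ell}2^{-j}\le 2$. By Bernstein's inequality for the growth of a polynomial away from $[-1,1]$, every $\zeta\in \mathbb{C}$ satisfies
$$
|P(\zeta)|\le 2\max_{\pm}\left|\zeta\pm\sqrt{\zeta^2-1}\right|^\ell\le 2(1+2|\zeta|)^\ell.
$$
Cauchy's estimate on the circle $|\zeta|=d/(2\ell)$ then gives
$$
|\psi(W_du)|\le 2\left(\frac{4e\ell}{d}\right)^d\le \left(\frac{22\ell}{d}\right)^d.
$$
It remains to note that $\ell/d\le \lceil\log_2(k+1)\rceil\le 3\log(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By Lemma~\ref{lem:finite dim} we may take $B=66\log(k+1)$ in Proposition~\ref{prop:all d}, and then $150B\le L$. The two bounds are~\eqref{eq:optimized} and the case $d=1$ of~\eqref{eq:all d}.
\end{proof}

\section{Proof of Theorem~\ref{thm:lattice}}

In a lattice, limited independence is enough to bound $\Pi$. This allows $\Omega$ to have polynomial size. The lattice facts that we use appear in~\cite[Sec.~1.d and Sec.~1.f]{LT79}.

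\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Since $X$ has nontrivial type, both $X$ and $X^*$ have finite cotype. They are therefore both $r$-concave, with some constant $C\ge 1$, for some even integer $r\ge 4$. That is, finite sequences in either space satisfy
$$
\Big(\sum_i\|y_i\|^r\Big)^{1/r}\le C\Big\|\Big(\sum_i|y_i|^r\Big)^{1/r}\Big\|.
$$

Fix $Q\ge 2$ and a field $\mathbb{F}$ of characteristic $2$ with $Q\le |\mathbb{F}|<2Q$. Choose distinct $t_1,\ldots,t_Q\in \mathbb{F}$ and a nontrivial additive character $\chi:\mathbb{F}\to \{-1,1\}$. Let $\Omega$ be the set of polynomials over $\mathbb{F}$ of degree less than $r$, and put $w_i(\omega)=\chi(\omega(t_i))$. Then $|\Omega|\le (2Q)^r$, and $w_1,\ldots,w_Q$ are $r$-wise independent uniform signs.

Since $r$ is even, Khintchine's inequality applies to these signs. Thus $\|\sum_ia_iw_i\|_r\le \sqrt{r}(\sum_ia_i^2)^{1/2}$ for all $a_1,\ldots,a_Q\in \R$. By the lattice functional calculus and $r$-concavity, any $y_1,\ldots,y_Q$ in $X$ or in $X^*$ satisfy
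\begin{equation}\label{eq:khintchine}
\E\Big[\Big\|\sum_{i=1}^Qw_iy_i\Big\|\Big]\le C\sqrt{r}\,\Big\|\Big(\sum_{i=1}^Q|y_i|^2\Big)^{1/2}\Big\|.
\end{equation}

Let $u:\Omega\to X$ take values in the unit ball, and put $x_i=\E[w_iu]$. Suppose that $x_1^*,\ldots,x_Q^*\in X^*$ satisfy $\|(\sum_i|x_i^*|^2)^{1/2}\|\le 1$. Then
$$
\sum_{i=1}^Qx_i^*(x_i)=\E\Big[\Big(\sum_{i=1}^Qw_ix_i^*\Big)(u)\Big]\stackrel{\eqref{eq:khintchine}}{\le} C\sqrt{r}.
$$
The supremum of the left hand side over all such functionals equals $\|(\sum_i|x_i|^2)^{1/2}\|$. A second use of~\eqref{eq:khintchine} therefore gives $\|\Pi\|_X\le C^2r$.

By $4$-wise independence, for fixed $\xi$ the function $f=\langle w(\xi),w\rangle$ satisfies $\|f\|_4^4\le 3Q^2$. So $\|f\|_1\ge \|f\|_2^3/\|f\|_4^2\ge \sqrt{Q/3}$. Lemma~\ref{lem:count} and~\eqref{eq:distortion} now yield
$$
\log|M(w)|\lesssim rQ\log Q\qquad\mathrm{and}\qquad c_X(M(w))\gtrsim \frac{\sqrt{Q}}{C^2r}.
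$$
For large $n$, choose $Q$ to be a sufficiently small multiple of $(\log n)/(r\log\log n)$. The remaining values of $n$ are covered by $D_n(X)\ge 1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:K}}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Take $\Omega=\{-1,1\}^s$ and $w(\omega)=\omega$ in Section~\ref{sec:ineq}. Then $M(w)=\Gamma_s$, $Q=s$ and $\Pi=W_1$. Proposition~\ref{prop:main} gives $K^{\mathrm{met}}(X)\le 7K(X)$.

Conversely, given $u:\Omega\to X$, define $F(g)=\E[gu]$ for $g\in L_1(\Omega)$. Then $\|F\|_{\Lip}\le \|u\|_{L_\infty(\Omega;X)}$. By~\eqref{eq:difference} we have $F(\mathsf{y})-F(\mathsf{x})=sW_1u(\xi)$. Hence~\eqref{eq:def metric K} implies that
\begin{equation}\label{eq:infinity to one}
\|W_1u\|_{L_1(\Omega;X)}\le K^{\mathrm{met}}(X)\|u\|_{L_\infty(\Omega;X)}.
\end{equation}

It remains to pass to $L_2$. We use Kahane's inequality with its optimal constant~\cite{LO94}: the $L_2$ norm of a vector-valued Rademacher sum is at most $\sqrt{2}$ times its $L_1$ norm.

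Fix $f:\Omega\to X$ with $\|f\|_{L_2(\Omega;X)}\le 1$, and let $X_0$ be the span of its values. Consider the subspace of $L_1(\Omega;X_0^*)$ that consists of the sums $g(\omega)=\sum_i\omega_ix_i^*$. By Kahane's inequality, the functional $g\mapsto \E[g(\omega)(f(\omega))]$ has norm at most $\sqrt{2}$ on this subspace. Since $X_0$ is finite dimensional, the Hahn--Banach theorem represents it by some $u:\Omega\to X_0$ with $\|u\|_{L_\infty(\Omega;X)}\le \sqrt{2}$. Then $W_1u=W_1f$, and so
\begin{equation*}
\|W_1f\|_{L_2(\Omega;X)}\le \sqrt{2}\,\|W_1u\|_{L_1(\Omega;X)}\stackrel{\eqref{eq:infinity to one}}{\le} 2K^{\mathrm{met}}(X).\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem~\ref{thm:ext}}\label{sec:ext}

Random sampling maps $\Gamma_s$ into a low dimensional space with a small additive error. Proposition~\ref{prop:main} prevents this mapping from being close to a Lipschitz one.

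\begin{proof}[Proof of Theorem~\ref{thm:ext}]
The upper bound is due to~\cite{JL84}. For the lower bound, fix $\e\in (0,1)$ and $E>e_\e(\ell_1,\ell_1)$, so that $E\ge 1$.

Fix $s\in \N$ and let $\mathsf{x},\mathsf{y}\in \Gamma_s$ be as in~\eqref{eq:pair}. By~\eqref{eq:difference}, the distance $\Delta=\|\mathsf{x}-\mathsf{y}\|_1$ is not random, and by~\eqref{eq:first moment} we have $\Delta\ge s^{3/2}/3$.

We first truncate the metric at scale $\Delta$ in a standard way. Choose $m\in \N$ so that all the functions in $\Gamma_s$ take values in $[-m,m]$. Attach to the pairs $(\omega,j)\in \{-1,1\}^s\times\{-m,\ldots,m\}$ independent Poisson variables $N_{\omega,j}$ of mean $2^{-s}/\Delta$. For $x\in \Gamma_s$ let $b(x)\in \{0,1\}$ be the parity of $\sum_\omega\sum_{j\le x(\omega)}N_{\omega,j}$. Then
\begin{equation}\label{eq:rho}
\varrho(x,y)\eqdef \E\big[|b(x)-b(y)|\big]=\frac{1-e^{-2\|x-y\|_1/\Delta}}{2}\le \frac{\|x-y\|_1}{\Delta}.
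\end{equation}
So $(\Gamma_s,\varrho)$ is a finite subset of an $L_1$ space, and we may regard it as a subset of $\ell_1$. Its diameter is less than $1$, and $\varrho(\mathsf{x},\mathsf{y})>2/5$.

Put $k=\lceil\e^{-2}\log(2|\Gamma_s|)\rceil$. By~\eqref{eq:size} we have $k\lesssim s^2/\e^2$. Let $b_1,\ldots,b_k$ be independent copies of $b$, and define $g=\frac1k(b_1,\ldots,b_k):\Gamma_s\to \ell_1^k$. By Hoeffding's inequality and a union bound, some realization satisfies
\begin{equation}\label{eq:additive}
\forall\, x,y\in \Gamma_s,\qquad \big|\|g(x)-g(y)\|_1-\varrho(x,y)\big|\le \e.
\end{equation}

Let $S\subseteq \Gamma_s$ be a maximal set whose nonzero $\varrho$-distances are at least $\e$. It is $\e$-separated, and by~\eqref{eq:additive} the restriction $g|_S$ is $2$-Lipschitz with respect to $\varrho$. Extend $g|_S$, and compose the extension with the coordinate projection from $\ell_1$ onto $\ell_1^k$. This gives a $2E$-Lipschitz mapping $F:(\Gamma_s,\varrho)\to \ell_1^k$ that agrees with $g$ on $S$.

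Every $x\in \Gamma_s$ is within $\varrho$-distance $\e$ of $S$, so $\|F(x)-g(x)\|_1\le 2E\e+2\e$. Together with~\eqref{eq:additive}, this shows that
$$
\|F(\mathsf{x})-F(\mathsf{y})\|_1\ge \frac25-5\e-4E\e\ge \frac25-9E\e.
$$
On the other hand, by~\eqref{eq:rho} the mapping $F$ is $(2E/\Delta)$-Lipschitz in the original metric of $\Gamma_s$. Proposition~\ref{prop:main} and Lemma~\ref{lem:finite dim} give
$$
\E\big[\|F(\mathsf{x})-F(\mathsf{y})\|_1\big]\lesssim \frac{sE\log(k+1)}{\Delta}\lesssim \frac{E\log(2s/\e)}{\sqrt{s}}.
$$
Letting $s\to\infty$, we conclude that $E\ge 2/(45\e)$.
\end{proof}

\section{Comparison with earlier approaches}

The cube argument uses the type of the target, and the diamond argument uses its uniform convexity. This is why the exponents that they give depend on $X$. In Proposition~\ref{prop:main} the factor $\sqrt{Q}$ is a property of the source alone: it is the order of the norm of $\Pi$ on $L_1(\Omega)$. The target enters only through $\|\Pi\|_X$, which affects lower order terms.

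The linear fact behind the proof is classical. An operator from $L_1(\Omega)$ to $X$ is the same thing as a bounded function $u:\Omega\to X$, and its restriction to the span of $w_1,\ldots,w_Q$ is described by $\Pi u$. So an operator into a $K$-convex space is much smaller on this span than its norm would allow. Figiel, Johnson and Schechtman~\cite{FJS88} studied closely related factorizations of Euclidean subspaces through $L_1$.

Linearizing a Lipschitz mapping on a finite set by averaging its derivative is also an established method. It underlies the extension lower bound of Johnson and Lindenstrauss~\cite{JL84} and the discretization theorems of~\cite{Bou87,GNS12}. A direct use of it here would require a net in $L_1(\Omega)$, and hence exponentially many points in $|\Omega|$. The set $M(w)$ stays within distance $1$ of a $Q$-dimensional subspace, so it has only $(Q|\Omega|)^{O(Q)}$ points. Nevertheless, its shortest steps realize every coordinate direction of $L_1(\Omega)$, each with the same frequency by~\eqref{eq:periodization}. This is what produces the function $u_z$ on all of $\Omega$.

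Finally, Pisier's bound $K_d(X)\le B^d$ was used in metric geometry by Lafforgue~\cite{Laf09} and by Mendel and Naor~\cite{MN14}, to construct expanders with respect to spaces of nontrivial type. Here it serves to shrink the sample space $\Omega$, which raises the exponent from $1/4$ to $1/2$.

\begin{thebibliography}{99}

\bibitem{ALN08} S.~Arora, J.~R. Lee and A.~Naor. Euclidean distortion and the sparsest cut. {\em J. Amer. Math. Soc.} 21 (2008), 1--21.

\bibitem{Bon70} A.~Bonami. \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. {\em Ann. Inst. Fourier} 20 (1970), 335--402.

\bibitem{Bou87} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In {\em Geometrical aspects of functional analysis}, Lecture Notes in Math. 1267, Springer, 1987, 157--167.

\bibitem{BMW86} J.~Bourgain, V.~Milman and H.~Wolfson. On type of metric spaces. {\em Trans. Amer. Math. Soc.} 294 (1986), 295--317.

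\bibitem{BC05} B.~Brinkman and M.~Charikar. On the impossibility of dimension reduction in $\ell_1$. {\em J. ACM} 52 (2005), 766--788.

\bibitem{CNR} A.~Chang, A.~Naor and K.~Ren. Random zero sets with local growth guarantees. arXiv:2410.21931.

\bibitem{Enf69} P.~Enflo. On the nonexistence of uniform homeomorphisms between $L_p$-spaces. {\em Ark. Mat.} 8 (1969), 103--105.

\bibitem{FJS88} T.~Figiel, W.~B. Johnson and G.~Schechtman. Factorizations of natural embeddings of $\ell_p^n$ into $L_r$, I. {\em Studia Math.} 89 (1988), 79--103.

\bibitem{GNS12} O.~Giladi, A.~Naor and G.~Schechtman. Bourgain's discretization theorem. {\em Ann. Fac. Sci. Toulouse Math.} 21 (2012), 817--837.

\bibitem{IVV20} P.~Ivanisvili, R.~van Handel and A.~Volberg. Rademacher type and Enflo type coincide. {\em Ann. of Math.} 192 (2020), 665--678.

\bibitem{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.} 26 (1984), 189--206.

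\bibitem{JS09} W.~B. Johnson and G.~Schechtman. Diamond graphs and super-reflexivity. {\em J. Topol. Anal.} 1 (2009), 177--189.

\bibitem{Laf09} V.~Lafforgue. Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide. {\em J. Topol. Anal.} 1 (2009), 191--206.

\bibitem{LO94} R.~Lata{\l}a and K.~Oleszkiewicz. On the best constant in the Khinchin--Kahane inequality. {\em Studia Math.} 109 (1994), 101--104.

\bibitem{LN04} J.~R. Lee and A.~Naor. Embedding the diamond graph in $L_p$ and dimension reduction in $L_1$. {\em Geom. Funct. Anal.} 14 (2004), 745--747.

\bibitem{LT79} J.~Lindenstrauss and L.~Tzafriri. {\em Classical Banach spaces II}. Springer, 1979.

\bibitem{Mau03} B.~Maurey. Type, cotype and $K$-convexity. In {\em Handbook of the geometry of Banach spaces}, Vol.~2, North-Holland, 2003, 1299--1332.

\bibitem{MN13} M.~Mendel and A.~Naor. Spectral calculus and Lipschitz extension for barycentric metric spaces. {\em Anal. Geom. Metr. Spaces} 1 (2013), 163--199.

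\bibitem{MN13b} M.~Mendel and A.~Naor. Markov convexity and local rigidity of distorted metrics. {\em J. Eur. Math. Soc.} 15 (2013), 287--337.

\bibitem{MN14} M.~Mendel and A.~Naor. Nonlinear spectral calculus and super-expanders. {\em Publ. Math. IH\'ES} 119 (2014), 1--95.

\bibitem{Nao17} A.~Naor. A spectral gap precludes low-dimensional embeddings. arXiv:1611.08861.

\bibitem{Nao18} A.~Naor. Metric dimension reduction: a snapshot of the Ribe program. In {\em Proc. ICM 2018}, Vol.~1, 759--838.

\bibitem{Nao26} A.~Naor. De-H\"oldering factorization. arXiv:2609.07564.

\bibitem{NR26} A.~Naor and K.~Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079.

\bibitem{OAI26a} OpenAI. Metric Markov cotype two of $\ell_1$. Preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{OAI26b} OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint, 2026, \url{https://github.com/openai/math}.

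\bibitem{Pis80} G.~Pisier. Sur les espaces de Banach $K$-convexes. {\em S\'eminaire d'analyse fonctionnelle 1979--1980}, Exp.~11, \'Ecole Polytechnique, 1980.

\bibitem{Pis82} G.~Pisier. Holomorphic semi-groups and the geometry of Banach spaces. {\em Ann. of Math.} 115 (1982), 375--392.

\bibitem{Pis86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In {\em Probability and analysis}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

\end{thebibliography}

\end{document}
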